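\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\grad}{\operatorname{grad}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\ela}{\ell_{\alpha}}
\newcommand{\elb}{\ell_{\beta}}
\newcommand{\elg}{\ell_{\gamma}}
\newcommand{\mathH}{\mathbb{H}}
\newcommand{\mathR}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Kmax}{K_{\max}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thrm}{Theorem}
\newtheorem*{coro}{Corollary}

\title{The exact vanishing rate of Weil-Petersson sectional curvatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Weil-Petersson sectional curvature of every tangent $2$-plane, at every point of Teichm\"{u}ller space, up to a factor depending only on the topological type. The answer is expressed by the lengths and the dual graph of a short pants decomposition. In particular the curvature is at most a negative multiple of the cube of the product of the small geodesic-lengths. Wolpert had obtained the exponent seven and expected three. Three is optimal in every complex dimension above two. We also find the optimal power of the systole, and the leading coefficient of the curvature for a pair of short geodesics.
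\end{abstract}

\maketitle

\section{Introduction.}

Let $\mathcal T$ be the Teichm\"{u}ller space of hyperbolic surfaces $R$ of genus $g$ with $n$ cusps, and let $N=3g-3+n\ge1$ be its complex dimension. The sectional curvature $K$ of the Weil-Petersson metric is negative \cite{Tr,Wlchern}. For $N\ge2$ it is not bounded away from zero, since pinching geodesics produces almost flat planes \cite{Hu}. Wolpert expanded the curvature tensor for small lengths and classified the limiting flats \cite{Wlcurv}. Melrose and Zhu obtained full boundary expansions of the metric and decay rates for curvatures in normal and tangential directions \cite{MZ}.

We are concerned with how close to zero the curvature can be at a given surface. Write $\Kmax$ for the largest sectional curvature at $R$, and $\sigma$ for the product of the lengths of the primitive closed geodesics shorter than $1$. The best general bound known to us is Wolpert's $\Kmax\le-C\sigma^7$ \cite[Theorem 5]{Wlrate}. He stated two expectations. The first is that the optimal exponent is three. The second is that the curvature of an almost flat plane is governed by the decay of a Green's function across the surface, a full collar contributing the cube of its core length and a half collar the first power. We prove a two-sided estimate for all planes that confirms the second expectation and settles the first.

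Fix $L\ge1$ large enough that every surface of type $(g,n)$ has a geodesic pants decomposition with all lengths at most $L$ (Bers' theorem, \cite[Chapter 5]{Bu}). Let $\cP$ be any such decomposition of $R$. The gradients $\lambda_\alpha=\grad\ela^{1/2}$, $\alpha\in\cP$, are a complex basis of the tangent space. The dual graph of $\cP$ has the pairs of pants as vertices and the curves as edges. For vertices $Y,Z$ let $m(Y,Z)$ be the largest value of $\prod\elg^3$, the product being over the edges $\gamma$ of an embedded path from $Y$ to $Z$; thus $m(Y,Y)=1$. Define
\begin{equation}\label{weights}
w_{\alpha\alpha}=\ela^{-1},\qquad w_{\alpha\beta}=\ela\elb\max_{Y,Z}m(Y,Z)\quad(\alpha\ne\beta),
\end{equation}
where $Y$ is an end of $\alpha$ and $Z$ is an end of $\beta$. The symbols $\asymp$ and $\lesssim$ denote comparisons with positive constants depending only on $g$, $n$ and $L$.

\begin{thrm}
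For every orthonormal pair of tangent vectors $\mu=\sum a_\alpha\lambda_\alpha$ and $\nu=\sum b_\alpha\lambda_\alpha$,
\[
-K(\mu,\nu)\,\asymp\sum_{\alpha,\beta\in\cP}w_{\alpha\beta}\,\big|a_\alpha\overline{b_\beta}-b_\alpha\overline{a_\beta}\big|^2 .
\]
For $N\ge2$, $\ -\Kmax\asymp\min_{\alpha\ne\beta}w_{\alpha\beta}$.
\end{thrm}

The estimate holds for the full curvature operator, and gives the magnitude of each of its eigenvalues. It has the following consequence.

\begin{coro}
For $N\ge3$ we have $\Kmax\le-C\sigma^3$, and for $N=2$ we have $-\Kmax\asymp\sigma$. For $N\ge2$ and $\rho$ the systole,
\[
\Kmax\le-C\rho^{\kappa},\qquad \kappa=6g+3n-13+3\min(g,2).
\]
Here $C>0$ depends only on the topological type. None of the exponents can be lowered.
\end{coro}

For closed surfaces $\kappa=6g-7$. A bound $\Kmax\le-C\rho$ is stated in \cite[Theorem 1.1]{Hu}. Since $\kappa\ge2$, that bound does not hold; the estimate $O(\ela\elb)$ for a pair of short geodesics in \cite{Wlcurv} already shows this.

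In the last section we also find the leading coefficient. For disjoint short geodesics $\alpha,\beta$ on a surface of any type,
\[
K(\lambda_\alpha,\lambda_\beta)=-\tfrac94\,\langle\grad\log\ela,\grad\log\elb\rangle\,\big(1+O(\ela+\elb)\big),
\]
and these planes asymptotically realize $\Kmax$ when all curves of $\cP$ are short.

The argument of \cite{Wlrate} analyzes near equality in H\"{o}lder's inequality. We instead integrate the defect exactly, and obtain the curvature as a sum of squares. A Green's function formula of this kind underlies Wu's theorem that the curvature operator is non positive \cite{Wu}, and we claim no novelty for the identity. The rule of cubes and first powers, and the corresponding lower bound for the Green's function, are due to Wolpert \cite[\S4]{Wlrate}. The further ingredients are a supersolution that controls the squares of gradients, a flux argument that gives the matching upper bound across any configuration of collars, and an estimate for the inverse Gram matrix of the $\lambda_\alpha$. We do not track the dependence of the comparison constants on the topology.

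\section{Preliminaries.}

In this section and the next, $\alpha$ and $\beta$ are simple closed geodesics of length at most $L$ on $R=\mathH/\Gamma$, equal or disjoint. Apart from Theorem \ref{frame}, constants in these two sections depend only on $L$.

About a lift $\tilde\alpha$ we use coordinates $(x,t)$, where $x$ is the hyperbolic sine of the signed distance to $\tilde\alpha$ and $t$ is arc length for the projection to $\tilde\alpha$. The area element and Laplace-Beltrami operator are
\[
dA=dx\,dt,\qquad Df=\big((1+x^2)f_x\big)_x+(1+x^2)^{-1}f_{tt}.
\]
For a function $f$ on $R$ let $[f]_\alpha(x)$ be the mean of its lift over $0\le t\le\ela$. The flux of $\nabla f$ through the circle at $x$ is $\ela(1+x^2)[f]_\alpha'(x)$.

Our collar is $\cC_\alpha=\{|x|\le X_\alpha\}$, where $X_\alpha=\sinh r_\alpha=(2\sinh(\ela/2))^{-1}$. It is narrower than the standard collar, so these closed collars are embedded, and are disjoint for disjoint geodesics \cite[Chapter 4]{Bu}. We have
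\[
X_\alpha\asymp e^{r_\alpha}\asymp\ela^{-1},
\]
and $r_\alpha\ge r$ for a positive $r=r(L)$. Let $\cN_\alpha\subset\cC_\alpha$ be the $r$-neighborhood of $\alpha$.

We call the boundary circles of collars \emph{rims}. A rim has length at most $L+1$. Consider a pair of pants with boundary lengths $\ell_1,\ell_2>0$ and $\ell_3\ge0$, all at most $L$, a cusp having length zero. The seam joining the first two boundaries has length $d$ with
\[
\cosh d=\frac{\cosh(\ell_3/2)+\cosh(\ell_1/2)\cosh(\ell_2/2)}{\sinh(\ell_1/2)\sinh(\ell_2/2)} .
\]
Thus $d$ exceeds the sum of the two collar half widths by a bounded amount. It follows that \emph{the union of the rims in a pair of pants has bounded diameter}.

Tangent vectors to $\mathcal T$ are harmonic Beltrami differentials, with Hermitian product $\langle\mu,\nu\rangle=\int_R\mu\bar\nu\,dA$. The Riemannian metric is $\Re\langle\ ,\ \rangle$, as in \cite{Wlbhv}; the metric of \cite{Wlrate} is twice this. If $\tilde\alpha$ is the imaginary axis, Gardiner's formula \cite[\S2.3]{Wlbhv} reads
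\begin{equation}\label{gard}
\mu_\alpha:=\grad\ela=\frac2\pi\,\overline{\Theta_\alpha}\,(ds^2)^{-1},\qquad\Theta_\alpha=\sum B^*\Big(\frac{dz}z\Big)^2 ,
\end{equation}
the sum being over the cosets of the stabilizer of $\tilde\alpha$. There is one term for each lift of $\alpha$. In the hyperbolic metric its norm is $\sech^2$ of the distance to that lift.

In the coordinate $\log z=t+i\theta$ a harmonic Beltrami differential is $\mu=\bar f\sin^2\theta$, with $f$ holomorphic and $\ela$-periodic, and $\sin^2\theta=(1+x^2)^{-1}$. The mean $f_0$ of $f$ in $t$ does not depend on $\theta$, and unfolding (\ref{gard}) gives $\langle\mu,\mu_\alpha\rangle=\ela\overline{f_0}$. Since $[|\mu|^2]_\alpha(x)\ge|f_0|^2(1+x^2)^{-2}$ and $\lambda_\alpha=\mu_\alpha/(2\ela^{1/2})$, we obtain
\begin{equation}\label{local}
|\langle\mu,\lambda_\alpha\rangle|^2\lesssim\int_{\cN_\alpha}|\mu|^2\,dA .
\end{equation}

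We use two further results. The pairing $\langle\mu_\alpha,\mu_\beta\rangle$ is real \cite[\S1.1]{Wlbhv}, and Riera's formula \cite[Theorem 2]{Ri} gives
\begin{equation}\label{riera}
\langle\mu_\alpha,\mu_\beta\rangle=\frac2\pi\Big(\ela\delta_{\alpha\beta}+\sum\Big(u\log\frac{u+1}{u-1}-2\Big)\Big).
\end{equation}
The sum is over the $\Gamma$-orbits of ordered pairs of distinct lifts $(\tilde\alpha,\tilde\beta)$, and $u=\cosh d(\tilde\alpha,\tilde\beta)$. The second result is Wolpert's comparison on Bers regions.

\begin{theorem}\label{frame}\textup{\cite[Theorem 4.3]{Wlbhv}}
For a pants decomposition $\cP$ with lengths at most $L$ and all tangent vectors $\mu$, $\ \|\mu\|^2\asymp\sum_{\alpha\in\cP}|\langle\mu,\lambda_\alpha\rangle|^2$.
\end{theorem}

Equivalently, the Gram matrix $A_{\alpha\beta}=\langle\lambda_\alpha,\lambda_\beta\rangle$ has all eigenvalues comparable to $1$.

\section{The Green's function and exponential-distance sums.}

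The operator $\Delta=-2(D-2)^{-1}$ is self-adjoint and non negative on $L^2(R)$, with norm one. Its kernel is
\[
G(p,q)=\frac1\pi\sum_{B\in\Gamma}Q_1(\cosh d(p,Bq)),\qquad Q_1(u)=\int_0^1\frac{\tau^2\,d\tau}{u^2-\tau^2}\ge\frac1{3u^2};
\]
see \cite[\S1]{Fay}. If $F$ is $C^2$ with $F$ and $DF$ bounded, then $\Delta(2-D)F=2F$, because a bounded solution of $DF=2F$ vanishes. We write $(f,h)=\int_Rf\,\Delta h\,dA$.

The equation $((1+x^2)v')'=2v$ has the solutions $x$ and $\psi(x)=1+x\arctan x$. Set
\[
s(x)=\frac1{1+x^2},\qquad\phi(x)=\psi(x)-\frac\pi2|x|=\int_0^1\frac{\tau^2\,d\tau}{x^2+\tau^2}.
\]
Then $(2-D)s=4s^2$, and $D\phi=2\phi$ for $x\ne0$. Also $s/3\le\phi\le s$, and $3\phi=s\,(1+O(x^{-2}))$. These functions are familiar from \cite{Wlbhv,Wlcurv}. Summing over the lifts of $\alpha$, each with its own coordinate $x$, we define functions on $R$:
\[
P_\alpha=\sum s,\qquad S_\alpha=\sum s^2,\qquad U_\alpha=\sum\phi .
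\]
By (\ref{gard}), $|\mu_\alpha|\le\frac2\pi P_\alpha$. Since $\log\sech^2$ has Lipschitz constant $2$, we have the Harnack inequality
\begin{equation}\label{harnack}
P_\alpha(p)\le e^{2d(p,q)}P_\alpha(q).
\end{equation}
It holds for $U_\alpha$ with an extra factor $3$. Convergence of the sums follows from a standard packing argument.

\begin{lemma}\label{size}
At any $z\in\mathH$, the lifts of $\alpha$ at distance at least $r_\alpha$ contribute $O(\ela^2)$ to $P_\alpha$, and there is at most one other lift. In particular $P_\alpha\lesssim1$ on $R$, and $P_\alpha\lesssim\ela^2$ outside the interior of $\cC_\alpha$.
\end{lemma}
\begin{proof}
The $r_\alpha$-neighborhoods of the lifts are disjoint. For a lift at distance $d\ge r_\alpha$, take the disc of radius $r$ whose center is on the perpendicular from $z$, at distance $r_\alpha-r$ from the lift. These discs are disjoint, and on the disc $d(z,\cdot)\le d-r_\alpha+2r$. Hence
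\[
\sum\sech^2d\,\le\,4\sum e^{-2d}\,\lesssim\,e^{-2r_\alpha}\int_{\mathH}e^{-2d(z,\cdot)}\,dA\,\lesssim\,\ela^2.\qedhere
\]
\end{proof}

The first and second covariant derivatives of $s$, and of $\phi$ for $x\neq 0$, are $O(s)$. So we may differentiate termwise. We find that $(2-D)P_\alpha=4S_\alpha$, that $DU_\alpha=2U_\alpha$ off $\alpha$, and that the gradients are bounded. The next lemma says that $\Delta$ does not spread a higher power of $P_\alpha$ beyond $P_\alpha$ itself.

\begin{lemma}\label{super}
We have $P_\alpha=2\Delta S_\alpha$ and $\Delta(P_\alpha^{3/2})\lesssim P_\alpha$.
\end{lemma}
\begin{proof}
We omit the subscript. The first statement follows from $(2-D)P=4S$. Let $M=\sup P$ and $F=\frac32M^{1/2}P-P^{3/2}$. Then
\[
(2-D)F=P^{3/2}+6\,(M^{1/2}-P^{1/2})\,S+\tfrac34P^{-1/2}|\nabla P|^2\,\ge\,P^{3/2}.
\]
All terms are bounded, as $|\nabla P|\le2P$. Since $G$ is positive, $\Delta(P^{3/2})\le2F\le3M^{1/2}P$.
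\end{proof}

The basic quantity for a pair of geodesics is
\[
I_{\alpha\beta}=\int_\alpha P_\beta\,ds=\ela[P_\beta]_\alpha(0).
\]
Along $\tilde\alpha$, the distance to a disjoint lift $\tilde\beta$ has hyperbolic sine $(u^2-1)^{1/2}\cosh t$, for $t$ measured from the common perpendicular. Unfolding and substituting $\tau=\tanh t$ gives
\begin{equation}\label{Isum}
I_{\alpha\beta}=\ela\delta_{\alpha\beta}+\sum\int_{-1}^1\frac{d\tau}{u^2-\tau^2},
\end{equation}
with the same index set as (\ref{riera}). In particular $I_{\alpha\beta}=I_{\beta\alpha}$. The summand in (\ref{riera}) equals $\int_{-1}^1\tau^2(u^2-\tau^2)^{-1}d\tau$. Its ratio to the summand in (\ref{Isum}) lies in $[\frac13,1]$ and is $\frac13+O(u^{-2})$. With Lemma \ref{size} this gives
\begin{equation}\label{pairing}
\langle\mu_\alpha,\mu_\beta\rangle\asymp I_{\alpha\beta},\qquad 0\le\langle\mu_\alpha,\mu_\beta\rangle-\tfrac2\pi\ela\delta_{\alpha\beta}\lesssim\ela\elb^2 .
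\end{equation}

\begin{proposition}\label{twosided}
We have
\begin{equation}\label{upper}
(P_\alpha^{3/2},P_\beta^{3/2})\,\lesssim\int_RP_\alpha P_\beta^{3/2}\,dA\,\lesssim\,I_{\alpha\beta},
\end{equation}
and
\begin{equation}\label{lower}
G(p,q)\gtrsim\frac{I_{\alpha\beta}}{\ela\elb}\qquad\text{for }p\in\cN_\alpha,\ q\in\cN_\beta .
\end{equation}
\end{proposition}
\begin{proof}
Lemma \ref{super} and self-adjointness give
\[
(P_\alpha^{3/2},P_\beta^{3/2})\lesssim\int P_\alpha P_\beta^{3/2}\,dA=2\int S_\alpha\,\Delta(P_\beta^{3/2})\,dA\lesssim\int S_\alpha P_\beta\,dA .
\]
Unfolding $S_\alpha$ and using (\ref{harnack}),
\begin{equation}\label{unfold}
\int S_\alpha P_\beta\,dA=\ela\int_{\mathR}\frac{[P_\beta]_\alpha(x)}{(1+x^2)^2}\,dx,\qquad \ela[P_\beta]_\alpha(x)\le4(1+x^2)I_{\alpha\beta}.
\end{equation}
The integral is therefore at most $4\pi I_{\alpha\beta}$, which proves (\ref{upper}).

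Next let $E(p,q)=\sum_{B\in\Gamma}\sech^2d(p,Bq)$, so that $G\ge E/3\pi$. By the hyperbolic Pythagorean formula, the integral of $\sech^2d(p,\cdot)$ along $\tilde\beta$ is $2\sech^2d(p,\tilde\beta)$. So the mean of $E$ on $\alpha\times\beta$ is $2I_{\alpha\beta}/\ela\elb$. The function $E$ satisfies (\ref{harnack}) in each variable, and $\cN_\alpha,\cN_\beta$ have bounded diameter. This proves (\ref{lower}).
\end{proof}

\section{Estimating propagation across collars.}

We return to the decomposition $\cP$ and identify $I_{\alpha\beta}$ with the weights (\ref{weights}). The lower bound is in substance \cite[Proposition 3]{Wlrate}, where twisting arcs are counted. For the upper bound we avoid counting paths by following the flux of $\nabla U_\beta$.

\begin{proposition}\label{propagate}
For $\alpha,\beta\in\cP$,
\[
w_{\alpha\beta}\,\asymp\,\frac{I_{\alpha\beta}}{\ela\elb}\,\asymp\,\langle\grad\log\ela,\grad\log\elb\rangle .
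\]
\end{proposition}
\begin{proof}
The second comparison and the case $\alpha=\beta$ follow from (\ref{pairing}). Fix $\beta$ and let $U=U_\beta$. For a pair of pants $Y$, let $U_Y$ be the maximum of $U$ on the rims in $Y$. By (\ref{harnack}), $U\asymp U_Y$ on all these rims. If $Z$ is an end of $\beta$, then
\begin{equation}\label{start}
U_Z\asymp\elb^2 ;
\end{equation}
Lemma \ref{size} gives the upper bound and the nearest lift gives the lower bound.

Consider $\gamma\in\cP$, $\gamma\ne\beta$, and write $X=X_\gamma$. Let $Y$ and $Y'$ be the pants containing the rims $x=-X$ and $x=X$. The mean $v=[U]_\gamma$ solves $((1+x^2)v')'=2v$ on $[-X,X]$. With $v_\pm=v(\pm X)$,
\begin{equation}\label{ode}
v(x)=\frac{v_++v_-}{2\psi(X)}\,\psi(x)+\frac{v_+-v_-}{2X}\,x .
\end{equation}
Since $\psi(X)\asymp X\asymp\elg^{-1}$, we have
\begin{equation}\label{half}
v(0)\asymp\elg\,(U_Y+U_{Y'}).
\end{equation}
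The Harnack inequality across half the collar now gives $U_{Y'}\gtrsim\elg^2\,v(0)\gtrsim\elg^3U_Y$. By (\ref{start}), the inequality $U_{Y'}\gtrsim\elg^3U_Y$ also holds for $\gamma=\beta$. Multiplying along a path, we find for every vertex $Y_0$ that
\begin{equation}\label{vertex}
U_{Y_0}\gtrsim\elb^2\max_Zm(Y_0,Z),
\end{equation}
the maximum being over the ends $Z$ of $\beta$.

We now reverse (\ref{vertex}). From (\ref{ode}), $\psi'(X)>0$ and the identity $\psi-x\psi'=(1+x^2)^{-1}$, we have
\[
(1+X^2)\,v'(-X)\,\le\,\frac{v_+}{2X\psi(X)}-\frac X2\,v_- .
\]
So there is a constant $C_1$ such that
\begin{equation}\label{steep}
v'(-X)>0\quad\text{implies}\quad U_Y\le C_1\elg^3\,U_{Y'} .
\end{equation}
Call an edge $\gamma$, directed from $Y$ to $Y'$, \emph{steep} if the last inequality holds. Let $\cV$ be the set of vertices that can be reached from $Y_0$ along steep edges, including $Y_0$.

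We claim that $\cV$ contains an end of $\beta$. Suppose not. Take the union of the pants in $\cV$, remove the half collars along its boundary geodesics, and call the result $\Sigma$. On $\Sigma$ we have $DU=2U>0$. Cusps contribute no flux, since $\nabla U$ is bounded and the horocycles shrink. By the divergence theorem, the outward flux is positive on some rim of $\partial\Sigma$. By (\ref{steep}), the corresponding edge is steep and leads out of $\cV$. This is a contradiction.

There is thus an embedded path of steep edges from $Y_0$ to an end $Z$ of $\beta$. It has at most $N$ edges, so $U_{Y_0}\lesssim m(Y_0,Z)\,U_Z$. By (\ref{start}), the two sides of (\ref{vertex}) are comparable. Finally, for $\alpha\ne\beta$, (\ref{half}) with $\gamma=\alpha$ gives
\[
I_{\alpha\beta}\asymp\ela[U]_\alpha(0)\asymp\ela^2\elb^2\max_{Y,Z}m(Y,Z)=\ela\elb w_{\alpha\beta},
\]
where $Y$ and $Z$ range over the ends of $\alpha$ and $\beta$.
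\end{proof}

The weights differ greatly in size, so Theorem \ref{frame} alone does not allow us to pass between the basis $\lambda_\alpha$ and its dual. For a matrix $\Omega$ indexed by $\cP$ set $\|\Omega\|_w^2=\sum w_{\alpha\beta}|\Omega_{\alpha\beta}|^2$.

\begin{lemma}\label{matrix}
For the Gram matrix $A$ and every $\Omega$, $\ \|\Omega\|_w\lesssim\|A\Omega A\|_w$.
\end{lemma}
\begin{proof}
We first show that for all $\alpha,\beta,\gamma\in\cP$,
\begin{equation}\label{triple}
\ela w_{\alpha\gamma}\lesssim1,\qquad\elg\,w_{\alpha\gamma}w_{\gamma\beta}\lesssim w_{\alpha\beta}.
\end{equation}
The first inequality is immediate. The second is an equality if $\gamma$ equals $\alpha$ or $\beta$. If $\alpha=\beta\ne\gamma$, its left side is $O(1)$ and its right side is at least $1/L$. If the three curves are distinct, the left side is
\[
\ela\elb\,m(Y,Y')\,\elg^3\,m(Y'',Z)
\]
for ends $Y$ of $\alpha$, $Z$ of $\beta$ and $Y',Y''$ of $\gamma$. Join the two paths, using the edge $\gamma$ if $Y'\ne Y''$, and erase loops. This discards a bounded number of factors, each at most $L^3$. The product is therefore $O(\ela\elb\,m(Y,Z))$, as required.

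The matrix $A$ is real symmetric, and $A_{\alpha\beta}\asymp(\ela\elb)^{1/2}w_{\alpha\beta}$ by Proposition \ref{propagate}. So $A_{\alpha\alpha}\asymp1$, and (\ref{triple}) gives $A_{\alpha\gamma}A_{\gamma\beta}\lesssim A_{\alpha\beta}$. Hence the $(\alpha,\beta)$ entries of $A^0,\dots,A^{N-1}$ are $O(A_{\alpha\beta})$. By Theorem \ref{frame} and the Cayley-Hamilton theorem, $A^{-1}$ is a combination of these powers with bounded coefficients. Thus $|(A^{-1})_{\alpha\gamma}|\lesssim A_{\alpha\gamma}$, and by (\ref{triple})
\[
w_{\alpha\beta}\,|(A^{-1})_{\alpha\gamma}|^2\,\lesssim\,(\elg w_{\gamma\alpha})(\ela w_{\gamma\alpha}w_{\alpha\beta})\,\lesssim\,w_{\gamma\beta}.
\]
It follows that left multiplication by $A^{-1}$ is bounded for $\|\ \|_w$. By symmetry so is right multiplication.
\end{proof}

\section{Determining Weil-Petersson sectional curvature.}

For a complex basis $\mu_j$ of the tangent space, the curvature tensor is
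\[
R_{j\bar kl\bar m}=(\mu_j\overline{\mu_k},\mu_l\overline{\mu_m})+(\mu_j\overline{\mu_m},\mu_l\overline{\mu_k}),
\]
\cite[Theorem 4.2]{Wlchern}. Let $\cR$ be the quadratic form of the curvature operator on real bivectors, so that $\cR(\mu\wedge\nu)=K(\mu,\nu)\,|\mu\wedge\nu|^2$. To $\xi=\mu\wedge\nu$ we associate the tensor on $R\times R$
\[
\omega(p,q)=\mu(p)\overline{\nu(q)}-\nu(p)\overline{\mu(q)},
\]
and we extend to all real bivectors $\xi$ by linearity. Then $\omega=\sum\Omega_{jk}\,\mu_j(p)\overline{\mu_k(q)}$ with $\Omega$ skew-Hermitian. The norm $|\omega|$ is a function on $R\times R$, and $\omega_0(p)=\omega(p,p)$ is a purely imaginary function on $R$. The K\"{a}hler formula for curvature (see \cite[\S5]{Wlrate} for a simple bivector) is, in our normalization,
\[
\cR(\xi)=\tfrac12\sum R_{j\bar kl\bar m}\,\Omega_{jk}\Omega_{lm}.
\]
Write $\|\omega\|_G^2=\iint G\,|\omega|^2\,dA\,dA$. The following identity should be compared with \cite{Wu}.

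\begin{proposition}\label{squares}
For every real bivector,
\[
-\cR(\xi)=\tfrac12\|\omega\|_G^2+\tfrac12(\omega_0,\overline{\omega_0}),
\]
and both terms are non negative.
\end{proposition}
\begin{proof}
The first term of the tensor contributes $\frac12(\omega_0,\omega_0)=-\frac12(\omega_0,\overline{\omega_0})$. The second contributes $\frac12\iint G\,\omega(p,q)\,\omega(q,p)\,dA\,dA$, and $\omega(q,p)=-\overline{\omega(p,q)}$. Non negativity holds because $G>0$ and $\Delta\ge0$.
\end{proof}

For $\xi=\mu\wedge\nu$ and $\mu\bar\nu=f+ih$, the identity expands to
\begin{equation}\label{expanded}
-\cR(\mu\wedge\nu)=(|\mu|^2,|\nu|^2)-(f,f)+3(h,h).
\end{equation}
If $\mu,\nu$ are orthonormal for the Riemannian metric, then
\begin{equation}\label{mass}
\iint|\omega|^2\,dA\,dA=2+2(\Im\langle\mu,\nu\rangle)^2\in[2,4].
\end{equation}
For a closed surface, Proposition \ref{squares} and (\ref{mass}) give $\Kmax\le-\min G$. Together with \cite[Corollary 4]{Wlrate}, this already yields the exponent three in the closed case. We now prove the main result.

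\begin{theorem}\label{main}
Let $\xi$ be a real bivector, with $\omega=\sum\Omega_{\alpha\beta}\lambda_\alpha(p)\overline{\lambda_\beta(q)}$. Then
\[
-\cR(\xi)\asymp\sum_{\alpha,\beta\in\cP}w_{\alpha\beta}|\Omega_{\alpha\beta}|^2 .
\]
\end{theorem}
\begin{proof}
We begin with the upper bound. By Lemma \ref{size}, $|\lambda_\alpha|^2\lesssim\ela^{-1}P_\alpha^{3/2}$. So (\ref{upper}) and Proposition \ref{propagate} give
\begin{equation}\label{entry}
(|\lambda_\alpha|^2,|\lambda_\beta|^2)\lesssim w_{\alpha\beta}.
\end{equation}
The left side is the squared $G$-norm of $\lambda_\alpha(p)\overline{\lambda_\beta(q)}$. By the Cauchy-Schwarz inequality for the measure $G\,dA\,dA$,
\[
(\lambda_\alpha\overline{\lambda_\beta},\overline{\lambda_\alpha}\lambda_\beta)\le\iint G\,|\lambda_\alpha(p)\lambda_\beta(q)|\,|\lambda_\beta(p)\lambda_\alpha(q)|\,dA\,dA\le(|\lambda_\alpha|^2,|\lambda_\beta|^2).
\]
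Each term in Proposition \ref{squares} is the square of a seminorm of $\omega$. The triangle inequality and (\ref{entry}) now give $-\cR(\xi)\lesssim\|\Omega\|_w^2$.

For the lower bound, note that
\[
(A\Omega A)_{\alpha\beta}=\iint\omega(p,q)\,\overline{\lambda_\alpha(p)}\,\lambda_\beta(q)\,dA\,dA .
\]
The integral in $q$ is a harmonic Beltrami differential in $p$. For fixed $p$, $\overline{\omega(p,\cdot)}$ is a harmonic Beltrami differential in $q$. Applying (\ref{local}) in each variable,
\[
|(A\Omega A)_{\alpha\beta}|^2\lesssim\iint_{\cN_\alpha\times\cN_\beta}|\omega|^2\,dA\,dA .
\]
The sets $\cN_\alpha\times\cN_\beta$ are disjoint. On each of them $G\gtrsim w_{\alpha\beta}$, by (\ref{lower}) and Proposition \ref{propagate}. With Lemma \ref{matrix} and Proposition \ref{squares} we conclude that
\[
\|\Omega\|_w^2\lesssim\|A\Omega A\|_w^2\lesssim\|\omega\|_G^2\le-2\cR(\xi).\qedhere
\]
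\end{proof}

For the plane in the Introduction, $\Omega_{\alpha\beta}=a_\alpha\overline{b_\beta}-b_\alpha\overline{a_\beta}$, so the estimate stated there is a special case.

\begin{corollary}\label{extreme}
For $\alpha\ne\beta$ and non zero complex $a,b$ we have $-K(a\lambda_\alpha,b\lambda_\beta)\asymp w_{\alpha\beta}$. For $N\ge2$,
\[
-\Kmax\asymp\min_{\alpha\ne\beta}w_{\alpha\beta}.
\]
The curvature operator has $N^2$ non zero eigenvalues. Listed in order, they are comparable to the $N^2$ numbers $-w_{\alpha\beta}$ listed in order.
\end{corollary}
\begin{proof}
Take $|a|=|b|=1$. The bivector $a\lambda_\alpha\wedge b\lambda_\beta$ has norm comparable to $1$ by Theorem \ref{frame}, and its matrix has two unimodular entries and no others. This gives the first statement.

In general $\sum|\Omega_{\alpha\beta}|^2\asymp\iint|\omega|^2\,dA\,dA$, again by Theorem \ref{frame}. By (\ref{mass}), every plane has $-K\gtrsim\min w_{\alpha\beta}$. The diagonal may be left out of the minimum, because $w_{\alpha\beta}\lesssim1\lesssim w_{\alpha\alpha}$ for $\alpha\ne\beta$.

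The map $\xi\mapsto\omega$ vanishes on the bivectors that are anti-invariant under the complex structure. Up to a fixed scale, it maps the invariant bivectors isometrically onto the skew-Hermitian tensors with the $L^2$ norm. The last statement then follows from the min-max principle.
\end{proof}

\section{Vanishing rates and the leading coefficient.}

We begin with the three examples of \cite[\S6]{Wlrate}, where the curvature is bounded on one side. Keep the lengths of the curves that are not pinched bounded below. If $\gamma$ alone is pinched, then $w_{\alpha\beta}\asymp\elg^3$ when $\gamma$ separates $\alpha$ from $\beta$, and $w_{\alpha\gamma}\asymp\elg$. If $\alpha$ and $\beta$ alone are pinched, then $w_{\alpha\beta}\asymp\ela\elb$. By Corollary \ref{extreme}, these are the exact rates.

More generally, suppose $N\ge2$ and the pinched curves together do not separate $R$, as for the $A$ cycles of a homology basis. Then all $m(Y,Z)$ are comparable to $1$, and $-\Kmax$ is comparable to the product of the two smallest lengths in $\cP$. In these examples the constants also depend on the lower bound for the other lengths.

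\begin{corollary}\label{rates}
Let $N\ge2$ and $\kappa=6g+3n-13+3\min(g,2)$. Then
\[
-\Kmax\gtrsim\sigma^3,\qquad-\Kmax\gtrsim\rho^\kappa .
\]
There are surfaces with $\rho\to0$ and $-\Kmax\asymp\rho^\kappa$. For $N\ge3$ there are surfaces with $\sigma\to0$ and $-\Kmax\asymp\sigma^3$. For $N=2$, $-\Kmax\asymp\sigma$ on all of $\mathcal T$.
\end{corollary}
\begin{proof}
The primitive closed geodesics shorter than $1$ are simple and disjoint \cite[Chapter 4]{Bu}, so there are at most $N$ of them. One that is not in $\cP$ crosses a collar of $\cP$ and has length at least $2r$. Hence $\sigma\asymp\prod_{\alpha\in\cP}\ela$.

For $\alpha\ne\beta$, take a path from an end of $\alpha$ to an end of $\beta$ with the least number $k$ of edges. It uses neither $\alpha$ nor $\beta$, so
\[
w_{\alpha\beta}\gtrsim\sigma^3,\qquad w_{\alpha\beta}\ge\rho^{3k+2}.
\]
If $N=2$ then $k=0$ and $w_{\alpha\beta}\asymp\sigma$.

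The graph has $V=2g-2+n$ vertices and first Betti number $g$. So at most $\min(g,2)$ of the edges $\alpha,\beta$ are loops. If $k\ge1$, then $\alpha$ and $\beta$ have no common end, and the path contains exactly one end of each. Counting vertices gives
\[
k\le k_0:=V-3+\min(g,2).
\]
This also holds for $k=0$, since $N\ge2$ implies $k_0\ge0$. As $\kappa=3k_0+2$ and $\rho\le L$, the lower bounds follow from Corollary \ref{extreme}.

For sharpness, join $V$ vertices in a row. Attach loops at $\min(g,2)$ of the two extreme vertices. If $g>2$, double $g-2$ disjoint edges that join interior vertices. Complete each vertex to valence three with cusps. This describes a pants decomposition of type $(g,n)$. Let $\alpha$ be the loop at the first vertex if there is one, and otherwise the first edge of the row. Choose $\beta$ in the same way at the last vertex. For this pair $k=k_0$.

If all curves have the same small length, then that length is the systole and $w_{\alpha\beta}=\rho^\kappa$. If $N\ge3$, then $k_0\ge1$ and an undoubled edge $\gamma$ of the row separates $\alpha$ from $\beta$. Let $\elg\to0$ with the other lengths equal to $1$. Then $w_{\alpha\beta}=\elg^3\asymp\sigma^3$.
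\end{proof}

We finish with the leading coefficient. Write
\[
W_{\alpha\beta}=\langle\grad\log\ela,\grad\log\elb\rangle,
\]
a quantity given explicitly by (\ref{riera}).

\begin{theorem}\label{coefficient}
Let $\alpha\ne\beta$ be disjoint simple closed geodesics of length at most $\epsilon$, and let $a,b$ be non zero complex numbers. For small $\epsilon$,
\[
K(a\lambda_\alpha,b\lambda_\beta)=-\tfrac94\,W_{\alpha\beta}\,(1+O(\epsilon)),
\]
with constants independent of the surface and of its type. If $N\ge2$ and all curves of $\cP$ have length at most $\epsilon$, then for small $\epsilon$
\[
\Kmax=-\tfrac94\,(1+O(\epsilon^{1/2}))\min_{\alpha\ne\beta}W_{\alpha\beta},
\]
with constants depending on the type.
\end{theorem}
\begin{proof}
For the first statement we use the estimates of Section 3 with $L=1$. Write $I=I_{\alpha\beta}$, and apply (\ref{expanded}) to $a\mu_\alpha,b\mu_\beta$ with $|a|=|b|=1$.

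At each point either $P_\alpha\lesssim\epsilon^2$ or $P_\beta\lesssim\epsilon^2$, by Lemma \ref{size}. Since $\Delta$ has norm one, (\ref{upper}) gives
\[
(f,f)+(h,h)\lesssim\int P_\alpha^2P_\beta^2\,dA\lesssim\epsilon^2\int\big(P_\alpha P_\beta^{3/2}+P_\alpha^{3/2}P_\beta\big)\,dA\lesssim\epsilon^2I .
\]

We turn to the main term. Let $s_0$ be the largest term of $P_\alpha$ at a given point. Then $P_\alpha-s_0\lesssim\min(P_\alpha,\epsilon^2)\le\epsilon P_\alpha^{1/2}$. Expanding the square of (\ref{gard}),
\[
\Big|\tfrac{\pi^2}4|\mu_\alpha|^2-S_\alpha\Big|\le P_\alpha^2-S_\alpha\le2P_\alpha(P_\alpha-s_0)\lesssim\epsilon P_\alpha^{3/2}.
\]
The same holds for $\beta$. By (\ref{upper}) and Lemma \ref{super},
\[
(|\mu_\alpha|^2,|\mu_\beta|^2)=\frac{16}{\pi^4}(S_\alpha,S_\beta)+O(\epsilon I)=\frac8{\pi^4}\int S_\alpha P_\beta\,dA+O(\epsilon I).
\]
We evaluate the integral by (\ref{unfold}). The range $|x|>X_\alpha$ contributes $O(\epsilon I)$. On $\cC_\alpha$ every lift of $\beta$ is at distance at least $r_\beta$, so $P_\beta=3U_\beta(1+O(\epsilon^2))$ there. By (\ref{ode}), the even part of $[U_\beta]_\alpha(x)$ on the collar is $[U_\beta]_\alpha(0)\,\psi(x)$. Since $\int_{\mathR}\psi(x)(1+x^2)^{-2}dx=3\pi/4$, and the range $|x|>X_\alpha$ contributes $O(\epsilon^2)$ to this integral, we find
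\[
(|\mu_\alpha|^2,|\mu_\beta|^2)=\frac6{\pi^3}\,I\,(1+O(\epsilon)).
\]

By (\ref{pairing}), $|a\mu_\alpha\wedge b\mu_\beta|^2$ and $\|\mu_\alpha\|^2\|\mu_\beta\|^2$ both equal $\frac4{\pi^2}\ela\elb(1+O(\epsilon))$. In (\ref{riera}) and (\ref{Isum}) every $u$ is at least $X_\alpha$, so $\langle\mu_\alpha,\mu_\beta\rangle=\frac2{3\pi}I\,(1+O(\epsilon))$. Therefore
\[
-K(a\lambda_\alpha,b\lambda_\beta)=\frac3{2\pi}\,\frac I{\ela\elb}\,(1+O(\epsilon))=\tfrac94\,W_{\alpha\beta}\,(1+O(\epsilon)).
\]

For the second statement let $\nu_\alpha=\mu_\alpha/\|\mu_\alpha\|$ and $c_{\alpha\beta}=(|\nu_\alpha|^2,|\nu_\beta|^2)$. We have just shown that $c_{\alpha\beta}=\frac94W_{\alpha\beta}(1+O(\epsilon))$ for $\alpha\ne\beta$. By (\ref{local}), (\ref{lower}) and (\ref{entry}), $c_{\alpha\beta}\asymp w_{\alpha\beta}$ for all pairs. So for small $\epsilon$ the least $c_{\alpha\beta}$ is off the diagonal.

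Given an orthonormal pair, write $\omega=\sum\Omega_{\alpha\beta}\nu_\alpha(p)\overline{\nu_\beta(q)}$. The Gram matrix of the $\nu_\alpha$ is within $O(\epsilon)$ of the identity, so (\ref{mass}) gives $\sum|\Omega_{\alpha\beta}|^2\ge2-O(\epsilon)$. Outside $\cC_\alpha$ we have $P_\alpha^2\lesssim\epsilon P_\alpha^{3/2}$. By (\ref{upper}), the part of $\nu_\alpha(p)\overline{\nu_\beta(q)}$ outside $\cC_\alpha\times\cC_\beta$ thus has squared $G$-norm $O(\epsilon\,c_{\alpha\beta})$. The sets $\cC_\alpha\times\cC_\beta$ are disjoint, and consequently
\[
\|\omega\|_G^2=(1+O(\epsilon^{1/2}))\sum c_{\alpha\beta}|\Omega_{\alpha\beta}|^2 .
\]
Proposition \ref{squares} gives $-K\ge(1-O(\epsilon^{1/2}))\min c_{\alpha\beta}$ for every plane. The first statement, applied to a minimizing pair, gives the opposite inequality for $\Kmax$.
\end{proof}

\end{document}
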